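\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon_n}

\begin{document}

\title{High-dimensional Einstein manifolds with sectional curvature bounded from above}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a complete $n$-dimensional Einstein manifold with $Ric=n-1$. We prove that there is an absolute constant $\delta>0$ such that, for large $n$, the condition $1-\delta\le K\le 4-\frac{37}{n}$ forces constant curvature. Thus rigidity persists below quarter pinching, by a margin that does not depend on the dimension. The upper bound is sharp to second order: any number larger than $36$ can replace $37$, and the quaternionic projective spaces show that no number smaller than $36$ can. We also show that the lower bound may be any positive constant, provided the Weyl tensor satisfies $|W|^2\le cn^3$ for a small $c$ independent of $n$.
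\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$, $n\ge4$, be a complete connected Einstein manifold with positive scalar curvature. We normalize it by
$$Ric=(n-1)g,$$
so that the sectional curvature $K$ has mean value $1$ at every point. A question going back to Berger \cite{Be} asks which bounds on $K$ force $g$ to be one of the standard metrics.

In dimension four this question has a long history, including the work of Gursky and LeBrun \cite{GL} and Yang \cite{Ya}. Upper bounds for $K$ were treated by Costa \cite{Co}, Zhang \cite{Zh}, and Cao and Tran \cite{CT}. After the partial results \cite{Ch, GM}, the classification of Einstein four-manifolds with $K\ge0$ has been announced in the preprints \cite{O1,O2}.

Much less is known in higher dimensions. Tachibana \cite{Ta} treated nonnegative curvature operator. Brendle \cite{Br} proved that Einstein manifolds with nonnegative isotropic curvature are locally symmetric, which covers all weakly $\frac14$-pinched Einstein metrics. Xu and Gu \cite{XG} obtained rigidity under one-sided bounds, such as $K\ge1-\frac3{n+2}$. Below quarter pinching, Petersen and Tao \cite{PT} determined the diffeomorphism type within a margin depending on $n$, and Abresch and Meyer \cite{AM} proved a topological sphere theorem with a uniform margin in odd dimensions. We know of no isometric rigidity theorem for Einstein metrics that passes quarter pinching by a uniform margin.

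In this paper we determine the sharp upper bounds in high dimensions. The first two theorems involve the Weyl tensor $W$, with $|W|^2=\sum W_{ijkl}^2$. Bounded sectional curvature already implies $|W|^2\le Cn^3$ (Lemma 2.3), and the hypothesis is that this constant is small. For comparison, the rank one symmetric spaces and the products of two spheres have $|W|^2=O(n^2)$.

\begin{theorem}\label{T1}
For $\epsilon\in(0,1)$ and $\Lambda>0$ there is $c=c(\epsilon,\Lambda)>0$ with the following property. If $n\ge2/\epsilon$ and $(M^n,g)$ satisfies
$$-\Lambda\le K\le2-\epsilon,\qquad |W|^2\le cn^3,$$
then it has constant curvature.
\end{theorem}

The constant $2$ is optimal, since $S^p\times S^p$ has $0\le K\le2+\frac1{p-1}$. As soon as the curvature is bounded away from zero, however weakly, the threshold jumps from $2$ to $4$.

\begin{theorem}\label{T2}
For every $\kappa\in(0,1)$ there is $c=c(\kappa)>0$ with the following property. If $\epsilon>0$, $n\ge n_0(\kappa,\epsilon)$, and $(M^n,g)$ satisfies
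$$\kappa\le K\le 4-\frac{36+\epsilon}{n},\qquad |W|^2\le cn^3,$$
then it has constant curvature.
\end{theorem}

When $\kappa$ is close to $1$, the assumption on $W$ holds automatically. This gives our main theorem, which involves the sectional curvature alone.

\begin{theorem}\label{T3}
There is an absolute constant $\delta>0$ with the following property. Let $\epsilon>0$ and $n\ge n_0(\epsilon)$. If a complete Einstein manifold $(M^n,g)$ with $Ric=(n-1)g$ satisfies
$$1-\delta\le K\le4-\frac{36+\epsilon}{n},$$
then it has constant curvature $1$.
\end{theorem}

\begin{remark}
The hypothesis allows $K_{\min}/K_{\max}$ to be as small as $(1-\delta)/4+O(1/n)$, so it does not imply quarter pinching. In our normalization the quaternionic projective space of real dimension $n$ satisfies
$$1-\frac9{n+8}\le K\le4-\frac{36}{n+8}.$$
Hence neither $4$ nor $36$ can be improved in Theorems \ref{T2} and \ref{T3}.
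\end{remark}

\begin{remark}
These results fall short of a classification of positively curved Einstein manifolds in high dimensions. We do not know whether the assumption on $W$ can be dropped from Theorem \ref{T2}. The constant $\delta$ is small and we have not computed it. We also do not treat the exact endpoint $K\le4-\frac{36}{n+8}$.
\end{remark}

As in \cite{Br,Zh}, we start from Hamilton's evolution equation for the curvature, which is elliptic on an Einstein manifold. Estimating its cubic term by $C|W|^3$ gives rigidity only when $|W|^2$ is a small multiple of $n^2$. Instead we work with eigenvalues, in three steps.

First, in high dimensions the large eigenvalues of $W$ on symmetric tensors and on two-forms come from almost orthogonal pieces of $W$. This forces the two-forms with the largest eigenvalues to form an approximate Clifford system. Second, an approximate Hurwitz--Radon theorem shows that this system has $O(\log n)$ generators. Third, an average of Jacobi operators detects the term of order $1/n$ and singles out the quaternionic case.

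Several ingredients have precedents. The tensors $R^J$ and $R^S$ below, and their link with Clifford systems, are familiar from the Osserman problem \cite{Gi}. Averages of powers of the Jacobi operator are classical in the theory of harmonic spaces \cite{Bes2}. Lemma 2.2(1) is a form of Fujitani's estimate, see \cite[Chapter 12]{Bes}. Forming qubits from almost anticommuting operators is a standard idea in quantum information theory, compare \cite{CRSV}.

The paper is organized as follows. Section 2 contains the algebraic preliminaries and the key estimate, Lemma 2.4. Theorem \ref{T1} is proved in Section 3. In Section 4 we prove the approximate Hurwitz--Radon theorem, Lemma 4.1, and use it to describe the curvature tensor in Claim 4.2. Theorems \ref{T2} and \ref{T3} are proved in Section 5.

\section{Preliminaries}

For $n\times n$ matrices we write $\langle A,B\rangle=\tr A^*B$ and $|A|^2=\langle A,A\rangle$. The operator norm is $\|A\|$ and the trace norm is $|A|_1$. We also put $\tau=\frac1n\tr$, $\|A\|_\tau=|A|/\sqrt n$ and $P_A=(A^*A)^{1/2}$. The letter $C$ denotes absolute constants.

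Fix a point of $M$ and an orthonormal basis there. Then $R_{ijkl}=\delta_{ik}\delta_{jl}-\delta_{il}\delta_{jk}+W_{ijkl}$. Let $L,U>0$ be such that $1-L\le K\le1+U$, that is,
$$-L\le W(x,y,x,y)\le U\qquad\text{for orthonormal }x,y.$$
By polarization, $|W(x,y,z,v)|\le b:=6\max\{L,U\}$ for all unit vectors.

Define a self-adjoint operator $T$ on real $n\times n$ matrices by
$$(TA)_{ik}=\frac1nW_{ijkl}A_{jl}.$$
It preserves symmetric matrices and skew matrices, and $TI=0$. For skew $A$, the first Bianchi identity gives $n(TA)_{ik}=\frac12W_{ikjl}A_{jl}$. The singular value decomposition gives $n|\langle TA,B\rangle|\le b|A|_1|B|_1$, and therefore
\begin{equation}\label{op}
\|TA\|\le\frac bn|A|_1\le\frac b{\sqrt n}|A|,\qquad |TA|\le\frac b{\sqrt n}|A|_1 .
\end{equation}
Suppose $A$ is a sum of eigenvectors with eigenvalues at least $\rho>0$. Then $A=TA'$ with $|A'|\le|A|/\rho$, so
\begin{equation}\label{flat}
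\|A\|\le\frac{b}{\rho\sqrt n}|A|.
\end{equation}

Choose an orthonormal eigenbasis $A_\nu$ of $T$, each member symmetric or skew, with eigenvalues $\lambda_\nu$. Put $c_\nu=2$ if $A_\nu$ is symmetric and $c_\nu=6$ if it is skew, and let
$$N=\frac{|W|^2}{n^2}=\sum\lambda_\nu^2 .$$
The skew eigenvectors contribute $N/4$ to this sum and the symmetric ones contribute $3N/4$. Hence
\begin{equation}\label{3N}
\sum c_\nu\lambda_\nu^2=3N.
\end{equation}

\begin{proposition}
If $(M,g)$ does not have constant curvature, then at some point $N>0$ and
\begin{equation}\label{boch}
\sum c_\nu\lambda_\nu^3\ge\Big(1-\frac1n\Big)N .
\end{equation}
\end{proposition}

\begin{proof}
The curvature tensor satisfies $\Delta R+Q(R)=2(n-1)R$, where
$$Q(R)_{ijkl}=R_{ijpq}R_{klpq}+2R_{ipkq}R_{jplq}-2R_{iplq}R_{jpkq};$$
see \cite{Ha,Br}. The terms of $Q(R)$ that are linear in $W$ cancel by the Bianchi identity, so $\Delta W+Q(W)=2(n-1)W$.

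Let $a_3$ and $s_3$ be the sums of $\lambda_\nu^3$ over the skew and the symmetric eigenvectors, respectively. Then
$$\langle Q(W),W\rangle=8n^3a_3+4n^3(a_3+s_3)=2n^3\sum c_\nu\lambda_\nu^3 .$$
By Myers' theorem $M$ is compact. At a maximum point of $|W|$ we have $\langle\Delta W,W\rangle\le0$, which is \eqref{boch}.
\end{proof}

\begin{lemma}
(1) The eigenvalues of $T$ on symmetric matrices have absolute value at most $\min\{L,U\}$.

(2) If $J$ is skew, $|J|=1$ and $\omega=\tr P_J/\sqrt n\in(0,1]$, then
$$3\langle TJ,J\rangle\le U\omega^2+\min\{L,U\}(1-\omega^2)+\frac{2U}n .$$
\end{lemma}

\begin{proof}
(1). Let $S$ be symmetric and trace-free, with eigenvalues $s_i$. In its eigenbasis put $w_{ij}=W_{ijij}$, so that $n\langle TS,S\rangle=\sum w_{ij}s_is_j$. The symmetric matrices $(L+w_{ij})$ and $(U-w_{ij})$ have nonnegative entries, with row sums $nL$ and $nU$. These numbers therefore bound their norms. Since $\sum s_i=0$, the assertion follows.

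(2). Write $J=OP$ with $P=P_J$. Here $O$ commutes with $P$ and is a skew isometry of the range of $P$. For a standard Gaussian vector $z$ put $x=P^{1/2}z$ and $y=Ox$. Then $x\perp y$ and $|x|=|y|$. Moreover $\E xx^*=\E yy^*=P$ and $\E yx^*=J$. By Wick's formula,
$$3n\langle TJ,J\rangle+n\langle TP,P\rangle=\E\, W(x,y,x,y)\le U\,\E|x|^4=U(n\omega^2+2).$$
The trace-free part of $P$ has squared norm $1-\omega^2$. Now apply (1).
\end{proof}

From now on $\E$ denotes the average over unit vectors $x$. For a linear map $\Psi$ from symmetric matrices to a Euclidean space, with Hilbert--Schmidt norm $|\Psi|$, we have
\begin{equation}\label{avg}
\E|\Psi(xx^*)|^2=\frac{|\Psi(I)|^2+2|\Psi|^2}{n(n+2)} .
\end{equation}
Let $h=W(x,\cdot,x,\cdot)=nT(xx^*)$. This matrix is symmetric and trace-free, and its eigenvalues lie in $[-L,U]$.

\begin{lemma}
We have $|W|^2\le LUn^3$. Moreover, \eqref{boch} is equivalent to
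\begin{equation}\label{jac}
\E\big[\,3(n-1)\tr h^2-(n+4)\tr h^3-5n\langle Th,h\rangle\big]\le0 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{avg}, applied also to the component of $h$ along each $A_\nu$,
$$\E\tr h^2=\frac{3n}{2(n+2)}N,\qquad \E\langle Th,h\rangle=\frac{2n}{n+2}s_3 .$$
Since $\tr(U-h)(h+L)\ge0$, we have $\tr h^2\le LUn$. Thus $N\le\frac23(n+2)LU\le LUn$.

To average $\tr h^3$, pair the six factors $x$ in all possible ways. A pairing inside one copy of $W$ gives zero. The remaining eight pairings add up to $\tr\hat W^3$, where $(\hat WA)_{ap}=(W_{apbq}+W_{bpaq})A_{bq}$. The operator $\hat W$ equals $-nT$ on symmetric matrices and $3nT$ on skew matrices. Hence
$$\E\tr h^3=\frac{n^2(27a_3-s_3)}{(n+2)(n+4)} .$$
So the left side of \eqref{jac} equals $\frac{9n^2}{2(n+2)}\big[(1-\frac1n)N-6a_3-2s_3\big]$.
\end{proof}

For $S$ symmetric and $J$ skew, define curvature tensors
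$$R^S_{ijkl}=S_{ik}S_{jl}-S_{il}S_{jk},\qquad R^J_{ijkl}=2J_{ij}J_{kl}+J_{ik}J_{jl}-J_{il}J_{jk},$$
and write $R^\nu=R^{A_\nu}$. The Bianchi identity gives
\begin{equation}\label{pair}
\langle W,R^\nu\rangle=nc_\nu\lambda_\nu .
\end{equation}
The key estimate says that the factor $3$ in \eqref{3N} disappears if only large eigenvalues are counted.

\begin{lemma}
Assume $N>0$ and put $\rho=(N/n)^{1/5}$. Then
$$\sum_{\lambda_\nu\ge\rho}c_\nu\lambda_\nu^2\le(1+8b^2\rho)N .$$
\end{lemma}

\begin{proof}
Expand $\langle R^\mu,R^\nu\rangle$ into at most $16$ terms with coefficients $\pm1$. Those in which the two tensors group the four indices into the same pairs add up to $c_\nu\delta_{\mu\nu}$. Every other term is $\pm\tr(A_\mu A_\nu A_\mu A_\nu)$, which is at most $\|A_\mu\|^2$ in absolute value. By \eqref{flat},
\begin{equation}\label{gram}
|\langle R^\mu,R^\nu\rangle-c_\nu\delta_{\mu\nu}|\le\frac{16b^2}{n\lambda_\mu^2}\qquad\text{if }\lambda_\mu>0 .
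\end{equation}
At most $N/\rho^2$ eigenvalues satisfy $\lambda_\nu\ge\rho$. So the Gram matrix of the corresponding tensors $R^\nu/\sqrt{c_\nu}$ has norm at most $1+8b^2N/(n\rho^4)=1+8b^2\rho$. It follows that
$$\sum_{\lambda_\nu\ge\rho}\frac{\langle W,R^\nu\rangle^2}{c_\nu}\le(1+8b^2\rho)|W|^2,$$
and \eqref{pair} finishes the proof.
\end{proof}

\section{Einstein manifolds with sectional curvature less than two}

\begin{proof}[Proof of Theorem \ref{T1}]
Suppose the curvature is not constant, and work at the point given by Proposition 2.1. Take $L=\Lambda+1$ and $U=1-\epsilon$. By Lemma 2.2, every eigenvalue of $T$ is at most $U$. We treat the eigenvalues below $\rho=(N/n)^{1/5}\le c^{1/5}$ by \eqref{3N} and the others by Lemma 2.4. This gives
$$\sum c_\nu\lambda_\nu^3\le3\rho N+(1-\epsilon)(1+8b^2\rho)N .$$
If $(3+8b^2)c^{1/5}<\epsilon/2$, the right side is less than $(1-\epsilon/2)N$. Since $n\ge2/\epsilon$, this contradicts \eqref{boch}.
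\end{proof}

\section{Einstein manifolds with positive sectional curvature}

A linear space of matrices consisting of multiples of orthogonal complex structures has dimension $O(\log n)$, by the Hurwitz--Radon theorem. We need a version that tolerates a small error in normalized Hilbert--Schmidt norm. It is essential that the bound improves exponentially in a power of $1/\eta$.

\begin{lemma}
There is an absolute constant $c_0>0$ with the following property. Let $\mathcal V$ be a $k$-dimensional space of real skew $n\times n$ matrices. Suppose every $J\in\mathcal V$ with $\|J\|_\tau=1$ satisfies
$$\|J\|\le\beta,\qquad\|P_J-I\|_\tau\le\eta .$$

(1) If $J_1,\dots,J_k$ is a basis that is orthonormal for $\|\cdot\|_\tau$, then
$$\|J_aJ_b+J_bJ_a+2\delta_{ab}I\|_\tau\le4\beta\eta .$$

(2) If $m$ is a positive integer and $m^2\beta\eta\le c_0$, then $k\le2m+32\beta^2n2^{-m}$.
\end{lemma}

\begin{proof}
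(1). Note that $\beta\ge1$. For a unit element $J$ we have $J^2+I=(I-P_J)(I+P_J)$, so $\|J^2+I\|_\tau\le2\beta\eta$. Apply this to $J_a$ and to $(J_a\pm J_b)/\sqrt2$.

(2). We may assume $k>2m$. Let $\gamma_a$ be the sign of the Hermitian matrix $iJ_a$, with the convention $\operatorname{sign}0=1$. Then $\gamma_a$ is a Hermitian involution and $\|\gamma_a-iJ_a\|_\tau\le\eta$. By (1),
$$\|\gamma_a\gamma_b+\gamma_b\gamma_a\|_\tau\le\zeta:=8\beta\eta\qquad(a\ne b).$$
The $\gamma_a$ are unitary. So a word of length $\ell$ in them can be simplified as in the Clifford algebra, with an error of at most $\ell^2\zeta$ in $\|\cdot\|_\tau$.

For $1\le j\le m$ put $Y_j=i\gamma_{2j-1}\gamma_{2j}$. For $F\subset\{1,\dots,m\}$ let $Y_F$ be the product of the $Y_j$, $j\in F$, in increasing order. In the Clifford algebra the $Y_j$ would be commuting Hermitian involutions that commute with $\gamma_a$ for all $a>2m$. For $s\in\{\pm1\}^m$ define
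$$M_s=2^{-m}\sum_F\Big(\prod_{j\in F}s_j\Big)Y_F,\qquad D_s=M_s^*M_s,\qquad p_s=\tau(D_s)=\|M_s\|_\tau^2 .$$
Then $D_s\ge0$ and $\sum_sD_s=I$. Call $s$ good if $p_s\le4\cdot2^{-m}$, and bad otherwise.

{\bf Step 1: the bad $s$ have small total weight.}
Up to an error $2m\zeta$, the matrix $\gamma_{2j}Y_F\gamma_{2j}$ equals $-Y_F$ if $j\in F$ and $Y_F$ otherwise. Let $s^j$ be $s$ with its $j$-th sign changed. By Parseval's identity on the cube,
$$\sum_s\big(\sqrt{p_s}-\sqrt{p_{s^j}}\big)^2\le\sum_s\|\gamma_{2j}M_s\gamma_{2j}-M_{s^j}\|_\tau^2\le4m^2\zeta^2 .$$
Let $\bar r\le2^{-m/2}$ be the mean of $\sqrt{p_s}$. The Poincar\'e inequality on the cube gives $\sum_s(\sqrt{p_s}-\bar r)^2\le m^3\zeta^2$. For bad $s$ we have $\sqrt{p_s}-\bar r\ge\frac12\sqrt{p_s}$. Hence $\sum_{\rm bad}p_s\le4m^3\zeta^2$.

{\bf Step 2: a lower bound.}
Fix $a>2m$. The sum $\sum_s\tau(D_s\gamma_aD_s\gamma_a)$ is the average of
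$$\tau\big(Y_{F_1}^*Y_{F_2}\gamma_aY_{F_3}^*Y_{F_4}\gamma_a\big)$$
over all quadruples with $F_1\triangle F_2=F_3\triangle F_4$. Each of these words equals $1$ in the Clifford algebra, so the sum is at least $1-Cm^2\zeta$. Its $s$-th term is $\|D_s^{1/2}\gamma_aD_s^{1/2}\|_\tau^2\le p_s$. By Step 1, the good terms add up to at least $3/4$ when $c_0$ is small.

For every matrix $X$ we have $\sum_s\|D_s^{1/2}XD_s^{1/2}\|_\tau^2\le\|X\|_\tau^2$, because $0\le D_s\le I$ and $\sum D_s=I$. Take $X=\gamma_a-iJ_a$, and assume $c_0\le1/4$, so that $\eta\le1/4$. The triangle inequality gives
$$\sum_{\rm good}\|D_s^{1/2}J_aD_s^{1/2}\|_\tau^2\ge\frac14 .$$

{\bf Step 3: an upper bound.}
For $z\in\mathbb C^k$ we have $\|\sum z_aJ_a\|\le\sqrt2\beta|z|$. Hence $\sum_a|\langle v,J_av'\rangle|^2\le2\beta^2$ for all unit vectors $v,v'\in\mathbb C^n$. Diagonalizing $D_s$, we find
$$\sum_a\|D_s^{1/2}J_aD_s^{1/2}\|_\tau^2\le2\beta^2np_s^2 .$$
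Sum over good $s$ and compare with Step 2. This gives $\frac14(k-2m)\le8\beta^2n2^{-m}$.
\end{proof}

We now assume the hypotheses of Theorem \ref{T2}, with $\epsilon\le1$ without loss of generality, and suppose that the curvature is not constant. We work at the point given by Proposition 2.1 and take
$$L=1-\kappa,\qquad u=36+\epsilon,\qquad U=3-\frac un .$$
In particular $b\le18$.

We write $\eps$ for any quantity bounded in absolute value by $C(\kappa)n^{-a}$, where $a>0$ is absolute. Both constants may change from line to line. Thus $\eps$ absorbs powers of $\log n$.

\begin{claim}
If $c=c(\kappa)$ is small and $n$ is large, then there are skew matrices $J_1,\dots,J_k$, orthonormal for $\|\cdot\|_\tau$, with the following properties.

(1) $1\le k\le C\log n$ and $N\le C\log n$.

(2) $\|J_a\|\le2b$ and $\|J_aJ_b+J_bJ_a+2\delta_{ab}I\|_\tau\le\eps$.

(3) The tensor $W_0=\sum_aR^{J_a}$ satisfies $|W-W_0|\le n\eps$.

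(4) Every eigenvalue of $T$ on symmetric matrices is at most $\eps$.
\end{claim}

\begin{proof}
By Lemma 2.2, the eigenvalues on symmetric matrices are at most $1-\kappa$, and all eigenvalues are at most $1+2/n$. For skew $J$ with $|J|=1$, the same lemma gives $3\langle TJ,J\rangle\le3-2(1-\omega^2)+6/n$. Therefore
\begin{equation}\label{near}
\|\sqrt nP_J-I\|_\tau^2=2(1-\omega)\le3\big(1-\langle TJ,J\rangle\big)+\frac6n .
\end{equation}

Put $t=N/n\le c$ and $\rho=t^{1/5}$. By \eqref{3N} and \eqref{boch}, the largest eigenvalue is at least $1/6$. Hence $N\ge1/36$ and $1/n\le36t\le36\rho$. Using \eqref{3N} and \eqref{boch} again,
$$\sum_{\lambda_\nu\ge\rho}c_\nu\lambda_\nu^3\ge\Big(1-\frac1n-3\rho\Big)N .$$
Together with Lemma 2.4 and $\lambda_\nu\le1+2/n$, this yields
\begin{equation}\label{conc}
\Big|\sum_{\lambda_\nu\ge\rho}c_\nu\lambda_\nu^2-N\Big|\le C\rho N,\qquad
\sum_{\lambda_\nu\ge\rho}c_\nu\lambda_\nu^2\Big(1+\frac2n-\lambda_\nu\Big)\le C\rho N .
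\end{equation}
All terms of the last sum are nonnegative.

We first bound $N$. Choose $c$ so small that $\sqrt\rho<\min\{\kappa,\frac12\}$. Let $\mathcal V$ be spanned by the eigenvectors with $\lambda_\nu\ge1-\sqrt\rho$; they are all skew. By \eqref{conc}, the eigenvalues in $[\rho,1-\sqrt\rho)$ contribute at most $C\sqrt\rho N$ to $\sum c_\nu\lambda_\nu^2$. For small $c$ those of $\mathcal V$ therefore contribute at least $N/2$, and so $\dim\mathcal V\ge N/48$.

By \eqref{flat} and \eqref{near}, Lemma 4.1 applies to $\mathcal V$ with $\beta=2b$ and $\eta=Ct^{1/20}$. Take $m=\lceil2\log_2(1/t)\rceil$. Since $t^{1/20}\log^2(1/t)\to0$ as $t\to0$, the condition $m^2\beta\eta\le c_0$ holds once $c$ is small. We obtain
$$\frac N{48}\le2m+128b^2nt^2=2m+128b^2tN .$$
For small $c$ the last term is absorbed by the left side. Since $1/t\le36n$, we conclude that $N\le C\log n$. This fixes $c$, independently of $\epsilon$ and $n$.

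It follows that $\rho$ and $\rho N$ are of size $\eps$. By \eqref{conc}, each eigenvalue $\lambda_\nu\ge\frac12$ equals $1+\eps$, and so for large $n$ its eigenvector is skew. The eigenvalues in $[\rho,\frac12)$ contribute only $\eps$ to $\sum c_\nu\lambda_\nu^2$. This proves (4).

Let $A_1,\dots,A_k$ be the eigenvectors with eigenvalue at least $\frac12$, and put $J_a=\sqrt nA_a$. We have $k\ge1$ because $\mathcal V\ne0$, and $N=6k+\eps$ by \eqref{conc}. This proves (1). Assertion (2) follows from \eqref{flat}, \eqref{near} and Lemma 4.1(1), applied to the span of the $J_a$. Finally $W_0=n\sum R^{A_a}$, so \eqref{pair} and \eqref{gram} give
$$\frac{|W-W_0|^2}{n^2}=N-12\sum_{a=1}^k\lambda_a+6k+O\Big(\frac{k^2}n\Big)=\eps .\qedhere$$
\end{proof}

\section{Rigidity of Einstein manifolds with curvature bounded from above}

We keep the assumptions and the notation of Claim 4.2. Write $h=h_++h_-$, where $h_+$ is the spectral part of $h=W(x,\cdot,x,\cdot)$ belonging to the eigenvalues greater than $\frac32$.

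\begin{claim}
Let $\chi=1$ if $k=3$, and $\chi=0$ otherwise. Then
$$\E|h_+|^2=9k+\eps,\qquad\E(\tr h_+)^2=9k^2+\eps,$$
$$n\,\E|Th_+|^2\le\eps,\qquad n\,\E\langle Th_+,h_+\rangle\le162\chi+\eps .$$
\end{claim}

\begin{proof}
Put $y_a=J_ax$ and $\Gamma_{ab}=\langle y_a,y_b\rangle$, and let
$$H=W_0(x,\cdot,x,\cdot)=3\sum_ay_ay_a^* .$$
By \eqref{avg}, for any real matrix $X$ with $\|X\|\le C$ the function $\langle x,Xx\rangle$ has mean $\tau(X)$ and variance $O(1/n)$. Hence $\E|\Gamma-I|^2\le Ck^2/n$. The Ricci contraction of $W-W_0$ has norm at most $Ck\sqrt n$. So \eqref{avg} and Claim 4.2(3) give $\E|h-H|^2\le\eps$.

Let $d=|h-H|+3|\Gamma-I|$. Both summands are norms of vector-valued homogeneous quadratic polynomials in $x$. For these, Gaussian hypercontractivity \cite[Chapter 5]{Ja} bounds the $L^4$ norm on the sphere by an absolute constant times the $L^2$ norm. Thus $\E(d^2+d^4)\le\eps$.

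Let $\Pi$ be an orthogonal projection of rank $k$ whose range contains all the $y_a$. Then $|H-3\Pi|=3|\Gamma-I|$, so $|h-3\Pi|\le d$. In particular $h_+$ has rank at most $k+d^2$. The function $\phi(\mu)=\mu\mathbf 1_{\{\mu>3/2\}}$ satisfies $|\phi(\mu)-\mu'|\le2|\mu-\mu'|$ for $\mu'\in\{0,3\}$. Expanding in eigenbases of $h$ and $\Pi$, we get $|h_+-3\Pi|\le2d$. Consequently $|h_+-H|_1\le3d\sqrt{2k+d^2}$, and
$$\E|h_+-H|_1^2\le\eps .$$
In view of \eqref{op}, of the bound $n|\langle TA,B\rangle|\le b|A|_1|B|_1$, and of $|H|_1\le Ck$, it suffices to prove the claim with $H$ in place of $h_+$.

The first two assertions follow from $|H|^2=9|\Gamma|^2$ and $\tr H=3\tr\Gamma$.

For the third, apply \eqref{avg} to $\Psi(A)=T(J_aAJ_a^*)$. Here $|\Psi|^2\le CN$. By Lemma 2.2(1) and Claim 4.2(2), we also have $|\Psi(I)|=|T(J_aJ_a^*-I)|\le\sqrt n\,\eps$. Hence $n\E|T(y_ay_a^*)|^2\le\eps$, and we sum over $a$.

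For the fourth, note that
$$n\langle TH,H\rangle=9\sum_{a,b}W(y_a,y_b,y_a,y_b).$$
The tensor $\E(y_a\otimes y_b\otimes y_a\otimes y_b)$ is $\frac1{n(n+2)}$ times a sum of three tensors of norm at most $Cn$. By Claim 4.2(3), we may therefore replace $W$ by $W_0$ in the average, with error $\eps$. Since $W_0(y_a,y_b,y_a,y_b)=3\sum_l\langle x,J_aJ_lJ_bx\rangle^2$, we obtain
$$n\,\E\langle TH,H\rangle=27\sum_{a,b,l}\tau(J_aJ_lJ_b)^2+\eps .$$
If two of the indices agree, the trace is that of a symmetric matrix times a skew one, and it vanishes. So the sum is zero for $k\le2$. Two cases remain.

{\bf Case 1: $k\ge4$.} Let $X=J_aJ_lJ_b$ with distinct indices, and let $J$ be a fourth generator. Up to $\eps$ in $\|\cdot\|_\tau$, we have $J^2=-I$ and $JX=-XJ$. Hence
$$\tau(X)=-\tau(JXJ)+\eps=\tau(XJ^2)+\eps=-\tau(X)+\eps ,$$
and the whole sum is $\eps$.

{\bf Case 2: $k=3$.} There are six terms with distinct indices. Each satisfies $|\tau(J_aJ_lJ_b)|\le\|J_lJ_b\|_\tau\le1+\eps$. This gives the bound $27\cdot6+\eps=162+\eps$.
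\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $f(\mu)=3(n-1)\mu^2-(n+4)\mu^3$. Then \eqref{jac} reads
\begin{equation}\label{last}
\E\big[\tr f(h_+)+\tr f(h_-)-5n\langle Th,h\rangle\big]\le0 .
\end{equation}
The eigenvalues of $h_+$ are at most $U=3-u/n$, so
$$\tr f(h_+)\ge\big(3(n-1)-(n+4)U\big)|h_+|^2\ge(u-15)|h_+|^2 .$$

Let $\bar\mu=\tau(h_-)=-\tau(h_+)\le0$ and $e=h_--\bar\mu I$. For $\mu\le\frac32$ and $n\ge18$,
\begin{align*}
f(\mu)-f(\bar\mu)-f'(\bar\mu)(\mu-\bar\mu)&=(\mu-\bar\mu)^2\big(3(n-1)-(n+4)(\mu+2\bar\mu)\big)\\
&\ge n(\mu-\bar\mu)^2 .
\end{align*}
Summing over the $n$ eigenvalues of $h_-$ and using $f(\bar\mu)\ge3(n-1)\bar\mu^2$, we get
$$\tr f(h_-)\ge3\Big(1-\frac1n\Big)(\tr h_+)^2+n|e|^2 .$$

For large $n$, Claim 4.2(4) gives $\langle Te,e\rangle\le\frac1{10}|e|^2$. Since $TI=0$,
\begin{align*}
5n\langle Th,h\rangle&=5n\langle Th_+,h_+\rangle+10n\langle Th_+,e\rangle+5n\langle Te,e\rangle\\
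&\le5n\langle Th_+,h_+\rangle+50n|Th_+|^2+n|e|^2 .
\end{align*}

Insert these three estimates into \eqref{last}. The terms $n|e|^2$ cancel, and Claim 5.1 leaves
$$9k(u-15)+27k^2-810\chi\le\eps .$$
Recall that $u=36+\epsilon$ and $k\ge1$. If $k\ne3$, the left side is at least $189$. If $k=3$, it equals $27(u-36)=27\epsilon$. Both are impossible for $n\ge n_0(\kappa,\epsilon)$. Hence the curvature is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $c=c(\frac12)$ be the constant of Theorem \ref{T2}, and put $\delta=\min\{\frac12,\frac c3\}$. If $1-\delta\le K\le4$, then Lemma 2.3 with $L=\delta$ and $U=3$ gives $|W|^2\le3\delta n^3\le cn^3$ at every point. So Theorem \ref{T2} applies with $\kappa=\frac12$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} U. Abresch and W. T. Meyer, \emph{A sphere theorem with a pinching constant below $1/4$}, J. Differential Geom. 44 (1996).

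\bibitem{Be} M. Berger, \emph{Sur quelques vari\'et\'es d'Einstein compactes}, Ann. Mat. Pura Appl. 53 (1961).

\bibitem{Bes2} A. L. Besse, \emph{Manifolds all of whose geodesics are closed}, Springer, 1978.

\bibitem{Bes} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{Br} S. Brendle, \emph{Einstein manifolds with nonnegative isotropic curvature are locally symmetric}, Duke Math. J. 151 (2010).

\bibitem{CT} X. Cao and H. Tran, \emph{Einstein four-manifolds of pinched sectional curvature}, Adv. Math. 335 (2018).

\bibitem{CRSV} R. Chao, B. Reichardt, C. Sutherland and T. Vidick, \emph{Overlapping qubits}, Proceedings of ITCS 2017.

\bibitem{Ch} L. Cheng, \emph{On positively curved Einstein four-manifolds with Euler characteristic at most three}, arXiv:2609.23337.

\bibitem{Co} \'E. Costa, \emph{On Einstein four-manifolds}, J. Geom. Phys. 51 (2004).

\bibitem{Gi} P. Gilkey, \emph{Geometric properties of natural operators defined by the Riemann curvature tensor}, World Scientific, 2001.

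\bibitem{GL} M. Gursky and C. LeBrun, \emph{On Einstein manifolds of positive sectional curvature}, Ann. Global Anal. Geom. 17 (1999).

\bibitem{GM} M. Gursky and A. Malchiodi, \emph{Einstein four-manifolds of positive sectional curvature and ADM mass}, arXiv:2609.30803.

\bibitem{Ha} R. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982).

\bibitem{Ja} S. Janson, \emph{Gaussian Hilbert spaces}, Cambridge University Press, 1997.

\bibitem{O1} OpenAI, \emph{Positively curved Einstein four-manifolds}, preprint, 2026, github.com/openai/math.

\bibitem{O2} OpenAI, \emph{Zero-plane rigidity for Einstein four-manifolds}, preprint, 2026, github.com/openai/math.

\bibitem{PT} P. Petersen and T. Tao, \emph{Classification of almost quarter-pinched manifolds}, Proc. Amer. Math. Soc. 137 (2009).

\bibitem{Ta} S. Tachibana, \emph{A theorem on Riemannian manifolds of positive curvature operator}, Proc. Japan Acad. 50 (1974).

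\bibitem{XG} H.-W. Xu and J.-R. Gu, \emph{Rigidity of Einstein manifolds with positive scalar curvature}, Math. Ann. 358 (2014).

\bibitem{Ya} D. Yang, \emph{Rigidity of Einstein 4-manifolds with positive curvature}, Invent. Math. 142 (2000).

\bibitem{Zh} Z. Zhang, \emph{Four-dimensional Einstein manifolds with sectional curvature bounded from above}, arXiv:1606.01157.

\end{thebibliography}

\end{document}
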